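\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\git}{/\!\!/}

\begin{document}
\title{Reductive quotient singularities in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$ the quotient of a smooth affine variety by a reductive group need not have rational singularities. We prove that it always has them up to nilpotence of Frobenius: the fibres of any resolution have the \'etale $\FF_p$-cohomology of a point. There is no restriction on the group, the dimension or the prime, and the proof does not use the existence of resolutions.
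\end{abstract}
\maketitle

\section{Introduction}

Let a reductive group $G$ act on a smooth affine variety $X$. In characteristic zero the quotient $X\git G$ is Cohen--Macaulay by M.~Hochster and J.~Roberts \cite{HR}, and has rational singularities by J.-F.~Boutot \cite{Bou}. Both proofs use the Reynolds operator, and both statements fail in characteristic $p$. In fact G.~Kemper \cite{Kem} showed that every reductive group which is not linearly reductive has a representation whose ring of invariants is not Cohen--Macaulay. One can still ask whether the failure of Boutot's theorem is killed by Frobenius:

\begin{Que}\label{que}
Let $\varphi\colon Y\to X\git G$ be a resolution of singularities in characteristic $p$. Is Frobenius nilpotent on $R^i\varphi_*\OO_Y$ for all $i>0$? Equivalently, is $R^i\varphi_*\FF_p=0$ for all $i>0$?
\end{Que}

This property was named \emph{$\FF_p$-rationality} by J.~Baudin, F.~Bernasconi and T.~Kawakami \cite{BBK}. They proved it for klt threefolds, and used it together with wild finite quotients to disprove the Frobenius-stable form of Grauert--Riemenschneider vanishing. A.~Chatzistamatiou and K.~R\"ulling had shown that $R^i\varphi_*\OO_Y=0$ for finite groups of order prime to $p$ \cite{CR1}, and that all finite quotients are Witt-rational \cite{CR2}, a statement which ignores $p$-torsion. We know of no general result for groups such as $\operatorname{SL}_2$.

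We answer Question \ref{que} affirmatively for all reductive groups, connected or not (Theorem \ref{main}). As consequences we obtain a congruence for the number of points in the fibres of a resolution, and the nilpotence of Frobenius on the part of non-negative degree in the local cohomology of a ring of invariants.

The proof replaces a fibre of $\varphi$ by the set of all valuations with a given centre. We study such sets by fibring them in lines, as M.~van der Put \cite{vdP} and E.~Hrushovski and F.~Loeser \cite{HL} do for non-archimedean spaces. Finite groups are handled by classical Smith theory; the corresponding statement for compact Lie groups is the Conner conjecture, proved by R.~Oliver \cite{Oli}. The main step is Proposition \ref{cartan}, which uses elementary divisors to contract a part of an orbit of $\GL_n$. It is a cohomological counterpart of the convexity of the norm along an orbit, found by G.~Kempf and L.~Ness \cite{KN}.

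\section{Reductive quotient singularities}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Varieties are integral and separated, and reductive groups are smooth but possibly disconnected. We write $H^i(Y)$ for $H^i_{\text{\'et}}(Y,\FF_p)$. We call $Y$ \emph{acyclic} if $H^0(Y)=\FF_p$ and $H^i(Y)=0$ for $i>0$.

\begin{Def}
A variety has \emph{reductive quotient singularities} if each of its closed points has a common \'etale neighbourhood with a point of $X\git G=\Spec k[X]^G$, for some reductive group $G$ acting on a smooth affine variety $X$.
\end{Def}

Examples are smooth varieties, their quotients by arbitrary finite groups, GIT quotients of smooth projective varieties, and moduli spaces of semistable vector bundles on a smooth projective curve.

\begin{Thm}\label{main}
Let $\varphi\colon Y\to Q$ be a proper birational morphism of varieties with reductive quotient singularities. Then all closed fibres of $\varphi$ are acyclic. Consequently $R\varphi_*\FF_p=\FF_p$, and Frobenius is nilpotent on $R^i\varphi_*\OO_Y$ for every $i>0$.
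\end{Thm}

\begin{Rem}
The sheaves $R^i\varphi_*\OO_Y$ themselves need not vanish. The quotient of a supersingular abelian surface by $\pm1$ in characteristic $2$ has an elliptic singularity \cite{Kat}.
\end{Rem}

\section{Acyclic sets of valuations}

\subsection{Preliminaries}

Let $(Y_\alpha)$ be a cofiltered system of proper $k$-schemes. If all $Y_\alpha$ are non-empty, then so is $\varprojlim Y_\alpha(k)$, because the spaces are quasi-compact and the maps are closed \cite{Sto}. Applying this to fibres, and using that $Y_\alpha$ is noetherian, we get:
\begin{equation}\label{stable}
\text{the image of $\textstyle\varprojlim Y_\beta(k)$ in $Y_\alpha(k)$ is the image of $Y_\beta(k)$ for $\beta\gg\alpha$.}
\end{equation}

\begin{Lem}\label{VB}
Let $f_\alpha\colon Y'_\alpha\to Y_\alpha$ be a morphism of such systems. Suppose that $\varinjlim H^*(f_\alpha^{-1}(y_\alpha))=\FF_p$ for every $(y_\alpha)\in\varprojlim Y_\alpha(k)$. Then $\varinjlim H^*(Y_\alpha)\to\varinjlim H^*(Y'_\alpha)$ is an isomorphism.
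\end{Lem}

\begin{proof}
Let $\mathcal F_\alpha$ be the kernel or the cokernel of $\FF_p\to f_{\alpha*}\FF_p$, or $R^if_{\alpha*}\FF_p$ with $i>0$. By the Leray spectral sequence it is enough to show that $\mathcal F_\alpha|_{Y_\beta}\to\mathcal F_\beta$ is zero for $\beta\gg\alpha$. The sheaf $\mathcal F_\alpha$ is constructible, so it is generated by finitely many sections over \'etale schemes $U\to Y_\alpha$ of finite type. Let $s$ be one of them, and let $N_\beta\subset U\times_{Y_\alpha}Y_\beta$ be the support of its image in $\mathcal F_\beta$.

Suppose that no $N_\beta$ is empty. Their images in $U$ are closed and decreasing, so they have a common closed point $u$. The fibres of the $N_\beta$ over $u$ are proper and non-empty, so they carry a compatible system of $k$-points $y_\beta$. Then $s$ is non-zero in $\varinjlim\mathcal F_{\beta,y_\beta}$. By proper base change this contradicts the hypothesis.
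\end{proof}

Let $L$ be a finitely generated extension of $k$. A \emph{model} of $L$ is a proper variety with function field $L$. We denote by
$$\Val(L)=\varprojlim X(k),$$
the limit being over all models, the set of valuations of $L$ which are trivial on $k$ and have residue field $k$. They may have any rank. For $v\in\Val(L)$ we write $\OO_v$ for the valuation ring, $\mm_v$ for its maximal ideal, and $|\cdot|$ for the valuation in multiplicative notation.

A subset $S\subset\Val(L)$ is \emph{closed} if it is an intersection of preimages of closed subsets of models. For example, $\{v:\Sigma\subset\mm_v\}$ is closed for any $\Sigma\subset L$. By \eqref{stable}, the image $S_X$ of a closed set $S$ in a model $X$ is closed. We put
$$H^i(S):=\varinjlim H^i(S_X).$$
We say that $S$ is \emph{connected} if $H^0(S)=\FF_p$, and \emph{acyclic} if moreover $H^i(S)=0$ for $i>0$. For a finitely generated extension $L\subset M$, the fibre of $\Val(M)\to\Val(L)$ over $v$ is a closed set, denoted by $\Val(M)_v$.

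Again by \eqref{stable}, any compatible system of closed subsets of the models with limit $S$ computes $H^*(S)$. This gives the following rules.
\begin{enumerate}[\upshape(A)]
\item $H^*(\bigcap S_j)=\varinjlim H^*(S_j)$ for a filtered family of closed sets.
\item Two closed sets have a Mayer--Vietoris sequence.
\item If a closed set $S'\subset\Val(M)$ maps to a closed set $S\subset\Val(L)$ with acyclic fibres, then $H^*(S)\simeq H^*(S')$. The same holds for the map from $S'$ to a closed subset of a model of $M$.
\end{enumerate}
Rule (C) is Lemma \ref{VB}. It applies in particular to bijections.

\subsection{Finite group action}

\begin{Lem}\label{smith}
Let $\Gamma$ be a finite group of $k$-automorphisms of $L$, and let $S\subset\Val(L)$ be closed, $\Gamma$-stable and acyclic. Then its image $S/\Gamma\subset\Val(L^\Gamma)$ is acyclic.
\end{Lem}

\begin{proof}
This is the standard argument of Smith theory. We use normal projective models $X$ on which $\Gamma$ acts, so that $H^*(S/\Gamma)=\varinjlim H^*(S_X/\Gamma)$. Clearly $S/\Gamma$ is connected. Let $\mathcal A$ be the direct image of $\FF_p$ under $S_X\to S_X/\Gamma$.

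Suppose that $\Gamma=\langle\sigma\rangle$ has order $p$. Put $\rho=1-\sigma$ and $\bar\rho=\rho^{p-1}$, and let $\mathcal B$ be the constant sheaf $\FF_p$ on the fixed locus. Looking at stalks, we find exact sequences
\begin{gather*}
0\to\bar\rho\mathcal A\to\mathcal A\to\rho\mathcal A\oplus\mathcal B\to0,\qquad
0\to\rho\mathcal A\to\mathcal A\to\bar\rho\mathcal A\oplus\mathcal B\to0,\\
0\to\bar\rho\mathcal A\to\FF_p\to\mathcal B\to0,
\end{gather*}
functorial in $X$. Take cohomology and pass to the limit. All groups vanish in large degrees, and those of $\mathcal A$ vanish in positive degrees. Descending induction in the first two sequences shows that those of $\rho\mathcal A$, $\bar\rho\mathcal A$ and $\mathcal B$ vanish in positive degrees. The third sequence gives the claim.

The case of a $p$-group follows by induction on its order. In general let $P\subset\Gamma$ be a Sylow $p$-subgroup. The operator $[\Gamma:P]^{-1}\sum_{\gamma\in\Gamma/P}\gamma$ splits the inclusion $\FF_p=\mathcal A^\Gamma\subset\mathcal A^P$. Hence $H^*(S/\Gamma)$ is a direct summand of $H^*(S/P)$.
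\end{proof}

The next lemma allows us to test acyclicity after a finite extension of the base.

\begin{Lem}\label{ext}
Let $L$ be separably closed in $M$, and let $S\subset\Val(M)_v$ be closed. Let $L_1/L$ be a finite normal extension, and let $v_1$ extend $v$. If the preimage $S_1\subset\Val(ML_1)_{v_1}$ of $S$ is acyclic, then so is $S$.
\end{Lem}

\begin{proof}
Let $\Gamma$ be the stabiliser of $v_1$ in $\operatorname{Aut}(L_1/L)=\operatorname{Aut}(ML_1/M)$. The extensions of a valuation to a normal extension are conjugate, so $S_1/\Gamma\to S$ is bijective. Apply Lemma \ref{smith} and (C).
\end{proof}

\subsection{Rational function fields}

In this subsection we fix $v\in\Val(L)$.

\begin{Lem}\label{line}
Put $E=\Val(L(s))_v$.
\begin{enumerate}[\upshape(i)]
\item Every connected closed subset of $E$ is acyclic.
\item Consider any family of inequalities $|f|<1$, where $f=cs^m$ or $f=c/\delta(s)$ with $c\in L$, $m\in\mathbb Z$ and $0\neq\delta\in L[s]$. The subset of $E$ which it defines is empty or acyclic.
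\end{enumerate}
\end{Lem}

\begin{proof}
By flattening \cite{RG}, we can compute with morphisms $Y\to X$ of normal models of $L\subset L(s)$ which have a section and whose fibres have dimension one. Let $x\in X$ be the centre of $v$. By proper base change, a $\mathbb Z/p$-torsor on $Y_x$ extends to the normal integral scheme $Y\times_X\Spec\OO^h_{X,x}$. The extension is trivial along the section. The generic fibre is a projective line, so the torsor is trivial there, and by normality it is trivial. Thus $H^1(Y_x)=0$.

The group $H^2_c(-,\FF_p)$ of a curve vanishes, so every closed subset of $Y_x$ also has $H^1=0$. Hence $H^i(S)=0$ for all closed $S\subset E$ and all $i>0$. This proves (i). By (A) and (B) it also shows that
\begin{equation}\label{tree}
\text{an intersection of connected closed subsets of $E$ is empty or connected.}
\end{equation}

For (ii) it remains to show that a single set $\{|f|<1\}$ is empty or connected. The image of a connected set is connected, so we may replace $L$ by a finite normal extension. The cases $c=0$ and $f$ constant are trivial.

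If $f=cs^m$, the set becomes $\{|u|<1\}$ for a coordinate $u$ on the projective line. It is the limit of the fibres over $(x,0)$ of proper birational morphisms $Y\to X\times\PP^1$ with $X$ normal. These fibres are connected by Zariski's theorem.

If $f=c/\delta$, write $\delta=c_0\prod_i(s-a_i)$. After a further extension there are $r_j\in L^\times$ with $|c_0|\prod_i\max(|r_j|,|a_j-a_i|)=|c|$. We have
$$|\delta(s)|\le|c_0|\prod_i\max(|s-a_j|,|a_j-a_i|),$$
with equality when $a_j$ is a root nearest to $s$. Therefore $\{|f|<1\}$ is the intersection of the sets $\{|r_j/(s-a_j)|<1\}$, and we conclude by \eqref{tree}.
\end{proof}

\begin{Lem}\label{mono}
Let $S\subset\Val(L(s_1,\ldots,s_d))_v$ be defined by any family, possibly empty, of inequalities $|cs_1^{m_1}\cdots s_d^{m_d}|<1$ with $c\in L$ and $m_i\in\mathbb Z$. Then $S$ is empty or acyclic.
\end{Lem}

\begin{proof}
By (A) we may assume that the family is finite. For a suitable $N>0$, the inequalities involving $s_d$ can be written as $|a_i|<|s_d|^N$ and $|s_d|^N<|b_j|$, where $a_i$ and $b_j$ are non-zero monomials in the other variables.

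A valuation of $L(s_1,\ldots,s_{d-1})$ has an extension satisfying them if and only if $|a_i/b_j|<1$ for all $i,j$. Indeed, one can take a monomial extension with $|s_d|$ of infinite order modulo the old value group; its residue field is still $k$. So the image of $S$ is a set of the same kind in $d-1$ variables. The fibres over it are acyclic by Lemma \ref{line}. We conclude by (C) and induction.
\end{proof}

For a valuation $w$ and $0\ne\pi\in\mm_w$ we put
$$\OO_w^\pi:=\{f:|\pi f^N|<1\text{ for all }N\ge0\}.$$
This is the localisation of $\OO_w$ at the radical of $(\pi)$, so it is a valuation ring.

\begin{Lem}\label{bounded}
Let $0\neq\pi\in\mm_v$, and let $\Delta\subset\OO_v^\pi[s_1,\ldots,s_d]$ be a finite set of polynomials, at least one of which has a unit among its coefficients. Then the set of $w\in\Val(L(s_1,\ldots,s_d))_v$ such that
$$s_1,\ldots,s_d\in\OO_w^\pi\quad\text{and}\quad\delta(s)\in(\OO_w^\pi)^\times\text{ for some }\delta\in\Delta$$
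is closed and acyclic.
\end{Lem}

\begin{proof}
The set is the union, over non-zero $\delta\in\Delta$, of the closed sets $B_\delta$ given by $|\pi s_i^N|<1$ and $|\pi/\delta^N|<1$ for all $i$ and $N$. Let $w_0\in\Val(L(s_1,\ldots,s_{d-1}))_v$ satisfy $s_1,\ldots,s_{d-1}\in\OO^\pi_{w_0}$.

The fibre of $B_\delta$ over $w_0$ is empty unless $\delta$, as a polynomial in $s_d$, has a coefficient which is a unit of $\OO^\pi_{w_0}$. Since $k$ is infinite, there is $a\in k$ at which all such $\delta$ take unit values. The composite of the $(s_d-a)$-adic valuation with $w_0$ lies in all the corresponding fibres. By Lemma \ref{line} their union, if non-empty, is connected and hence acyclic.

The image of our set is a set of the same kind, with $\Delta$ replaced by the set of coefficients of the powers of $s_d$. We conclude by (C) and induction.
\end{proof}

\subsection{Smooth varieties}

For a point $\eta$ of an affine scheme with values in a field, and an ideal $J$ of functions, we write $J(\eta)=\{f(\eta):f\in J\}$.

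\begin{Lem}\label{disc}
Let $v\in\Val(L)$, let $R\supset\OO_v$ be a valuation ring of $L$, and let $\fa\subset\mm_v$ be an ideal of $R$. Let $Y$ be a smooth affine variety, let $z\in Y(R)$, and put
$$J=\{f\in R\otimes k[Y]:f(z)\in\fa\}.$$
Then $D=\{w\in\Val(L(Y))_v:J\subset\mm_w\}$ is acyclic.
\end{Lem}

\begin{proof}
For $w\in D$, let $R_w$ be the valuation ring generated by $\OO_w$, $R$ and $k[Y]$. Then $JR_w=J\OO_w\subset\mm_w$. Hence any $h\in k[Y]$ with $h(z)\in R^\times$ is a unit of $R_w$, and inverting $h$ does not change $D$. So we may assume that there is an \'etale map $u\colon Y\to\mathbb A^d$.

Put $s=u-u(z)$ and $J_0=(\fa,s_1,\ldots,s_d)\subset R[s]$. Then $D$ maps to
$$D_0=\{w_0\in\Val(L(s))_v:J_0\subset\mm_{w_0}\}.$$
This set is non-empty, since the $|s_i|$ may be smaller than all of $|L^\times|$. It is acyclic by Lemma \ref{mono}. We show that $D\to D_0$ is bijective.

Extend $w_0\in D_0$ to an algebraic closure $\Omega$ of $L(s)$, with valuation ring $(\OO,\mm)$. The elements of $D$ over $w_0$ are induced by the points $\eta\in Y(\Omega)$ with $u(\eta)=u(z)+s$ and $J(\eta)\subset\mm$. The valuation ring $R'$ generated by $\OO$ and $R[s]$ is henselian, and $J_0R'\subset\mm$. Hensel's lemma gives $\eta_0\in Y(R')$ with $u(\eta_0)=u(z)+s$ and $\eta_0\equiv z\pmod{J_0R'}$. It satisfies $J(\eta_0)\subset\mm$.

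Let $\eta$ be another such point, and let $R''$ be generated by $R'$ and the coordinates of $\eta$. Both $\eta$ and $\eta_0$ are congruent to $z$ modulo the proper ideal $J(\eta)R''$. Since $u$ is \'etale, $\eta=\eta_0$.
\end{proof}

\begin{Pro}\label{tube}
Let $X$ be a smooth affine variety, and let $O\subset X$ be a smooth closed subvariety with ideal $I$. Then the set $S=\{w\in\Val(k(X)):I\subset\mm_w\}$ has the same cohomology as $\Val(k(O))$.
\end{Pro}

\begin{proof}
Let $J\subset k[X\times O]$ be the ideal of the graph of the inclusion, and put $S'=\{w\in\Val(k(X\times O)):J\subset\mm_w\}$. By (C) it suffices to show that the maps from $S'$ to $\Val(k(O))$ and to $S$ have acyclic fibres.

For the fibre over $v\in\Val(k(O))$, apply Lemma \ref{disc} with $Y=X$, $R=\OO_v\cdot k[O]$ and $\fa=0$, taking for $z$ the tautological point.

For $v\in S$, put $R=\OO_v\cdot k[X]$ and $\fa=IR\subset\mm_v$. The tautological point of $X(R)$ reduces to a point of $O(R/\fa)$. Since $O$ is smooth, and valuation rings of algebraically closed fields are henselian, this point lifts to $z\in O(R)$ after a finite normal extension of $k(X)$. Then $J$ generates the ideal $\{f\in R\otimes k[O]:f(z)\in\fa\}$. The fibre is acyclic by Lemmas \ref{disc} and \ref{ext}.
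\end{proof}

\section{Quotients by reductive groups}

\subsection{Orbits}

Let a connected linear algebraic group $G$ act on a variety $X$, and let $\xi\in X(L)$. The orbit map gives an inclusion of function fields $L(G\xi)\subset L(G)$. Let $H$ be the reduced stabiliser of $\xi$ over $\bar L$.

\begin{Lem}\label{orbit}
Assume that all components of $H$ are defined over $L$. Let $S\subset\Val(L(G\xi))_v$ be closed. If its preimage $W\subset\Val(L(G))_v$ is acyclic, then so is $S$.
\end{Lem}

\begin{proof}
Consider the fields $L(G\xi)\subset L(G/H)\subset L(G/H^\circ)\subset L(G)$. The generic fibre of $G\to G/H^\circ$ is an $H^\circ$-torsor. It becomes rational over a finite extension, since a connected linear algebraic group over an algebraically closed field is rational. By Lemmas \ref{mono} and \ref{ext} and by (C), the preimage of $S$ in $\Val(L(G/H^\circ))$ is acyclic.

The middle extension is Galois, so Lemma \ref{smith} applies to it. The first is purely inseparable, so it induces a bijection on valuations.
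\end{proof}

\subsection{$\GL_n$ action}

\begin{Pro}\label{cartan}
Let $G=\GL_n$ act on an affine variety $X$, and let $I\subset k[X]$ be a $G$-stable ideal. Let $v\in\Val(L)$ and $\xi\in X(L)$ satisfy $0\neq I(\xi)\subset\mm_v$. Denote by $g$ the generic element of $G$. Then
$$W=\{w\in\Val(L(G))_v:I(g\xi)\subset\mm_w\}$$
is acyclic.
\end{Pro}

\begin{proof}
Fix generators $f_1,\ldots,f_r$ of $I$. Let $\eta$ be a point of $X$ over a valued field with $I(\eta)\subset\mm_w$, and let $C$ be a subring of that field. Then
\begin{equation}\label{gen}
C\cdot I(\eta)\subset\mm_w\iff C\cdot f_i(\eta)\subset\mm_w\text{ for all }i.
\end{equation}
This follows from the identity $(chf_i)^2=(c^2f_i)(h^2f_i)$ for $c\in C$ and $h\in k[X]$.

Let $a,b$ be generic $n\times n$ matrices and $t=\operatorname{diag}(t_1,\ldots,t_n)$ a generic diagonal matrix. Embed $L(G)$ in $L(a,t,b)$ by $g=atb$. Let $C_0$ be the $k$-algebra generated by the entries of $a^{\pm1}$ and $b^{\pm1}$, and put
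\begin{gather*}
C=C_0[t_1/t_2,\ldots,t_{n-1}/t_n],\\
\widetilde W=\{w\in\Val(L(a,t,b))_v:\ C\cdot I(\xi)\subset\mm_w,\ C\cdot I(g\xi)\subset\mm_w\}.
\end{gather*}
We project $\widetilde W$ in two ways.

\smallskip
(i) \emph{The map $\widetilde W\to W$ has acyclic fibres.} Let $w_0\in W$, and let $\pi$ be an element of largest absolute value among the $f_i(\xi)$ and $f_i(g\xi)$. Then $0\neq\pi\in\mm_{w_0}$. We have $L(a,t,b)=L(G)(t,b)$. By \eqref{gen}, the fibre consists of the $w$ over $w_0$ such that
\begin{equation}\label{cond}
a,b\in\GL_n(\OO_w^\pi)\quad\text{and}\quad t_i/t_{i+1}\in\OO_w^\pi\text{ for all }i.
\end{equation}
The theory of elementary divisors over the valuation ring $R=\OO_{w_0}^\pi$ gives
$$g=a_0eb_0,\qquad a_0,b_0\in\GL_n(R),\quad e=\operatorname{diag}(e_1,\ldots,e_n),\quad e_i/e_{i+1}\in R.$$
Put $\tau_i=t_i/e_i$ and $b'=bb_0^{-1}$, so that $a=a_0eb'^{-1}t^{-1}$. Elementary divisors over $\OO_w^\pi$ are unique up to units. Hence \eqref{cond} is equivalent to
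$$\tau_i\in(\OO_w^\pi)^\times\text{ for all }i\quad\text{and}\quad b',\ eb'e^{-1}\in\GL_n(\OO_w^\pi).$$
Write $b'_{ij}=s_{ij}$ for $i\le j$, and $b'_{ij}=(e_j/e_i)s_{ij}$ for $i>j$. The conditions now say that all $\tau_i$ and $s_{ij}$ lie in $\OO_w^\pi$, and that $\delta=\tau_1\cdots\tau_n\det b'$ is a unit. The polynomial $\delta\in R[\tau,s]$ contains the monomial $\prod_i\tau_is_{ii}$ with coefficient $1$. So the fibre is acyclic by Lemma \ref{bounded}.

\smallskip
(ii) \emph{The set $\widetilde W$ is acyclic.} It maps to
$$B=\{w_1\in\Val(L(a,b))_v:C_0\cdot I(\xi)\subset\mm_{w_1}\}.$$
Let $\pi_0$ be an element of largest absolute value among the $f_i(\xi)$. By \eqref{gen}, the set $B$ is defined by $a,b\in\GL_n(\OO_{w_1}^{\pi_0})$. It is acyclic by Lemma \ref{bounded}, applied to $\det a\det b$.

Fix $w_1\in B$. Since $I$ is $G$-stable, the sets $C\cdot I(atb\xi)$ and $C\cdot I(tb\xi)$ have the same additive span. The ideal $I$ is spanned by weight vectors $f$ of the diagonal torus, and for these $f(tb\xi)=\chi(t)f(b\xi)$ with $\chi$ a character. Hence the fibre over $w_1$ is defined by monomial inequalities in $t_1,\ldots,t_n$ with coefficients in $L(a,b)$.

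The sets $C_0\cdot I(b\xi)$ and $C_0\cdot I(\xi)$ also have the same additive span. So the inequalities hold whenever all $|t_i|=1$, and the fibre is non-empty. It is acyclic by Lemma \ref{mono}.

\smallskip
By (C) we obtain $H^*(W)=H^*(\widetilde W)=H^*(B)=\FF_p$.
\end{proof}

\subsection{General reductive groups}

For a closed point $x$ of a variety $Q$, let $T_x\subset\Val(k(Q))$ be the closed set of valuations with centre $x$.

\begin{Pro}\label{centre}
If $Q$ has reductive quotient singularities, then $T_x$ is acyclic for every closed point $x\in Q$.
\end{Pro}

\begin{proof}
By Hensel's lemma, an \'etale neighbourhood $(Q',x')\to(Q,x)$ induces a bijection $T_{x'}\to T_x$. So we may assume that $Q=X\git G$ with $X$ smooth and affine, and that $\dim Q>0$. Embed $G$ in $\GL_n$. The variety $\GL_n\times^GX$ is smooth and affine, and its quotient by $\GL_n$ is $Q$. Thus we may assume that $G=\GL_n$.

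Let $O\subset X$ be the closed orbit over $x$, and let $I$ be its ideal. It contains the maximal ideal of $x$ in $k[Q]$. The set $\Val(k(O))$ is acyclic by Lemmas \ref{mono} and \ref{orbit}. By Proposition \ref{tube},
$$S=\{w\in\Val(k(X)):I\subset\mm_w\}$$
is acyclic.

Put $L=k(Q)$. The geometric generic fibre of $X\to Q$ contains a unique closed orbit $O_{\bar L}$, which is therefore Galois-stable. Let $X_0\subset X$ be the closure of its image, and put $M=k(X_0)$. The reduced geometric generic fibre of $X_0\to Q$ is $O_{\bar L}$, so $L$ is separably closed in $M$. Put
$$S_0=\{w\in\Val(M):I|_{X_0}\subset\mm_w\}.$$

The local ring of $X$ along $X_0$ is regular. Hence it is dominated by a valuation ring of $k(X)$ with residue field $M$. Composition with this valuation gives a map
\begin{equation}\label{place}
\Val(M)\to\Val(k(X))\quad\text{over }\Val(L).
\end{equation}
It comes from morphisms of models, so it induces maps on cohomology, and it sends $S_0$ to $S$. Thus $H^*(T_x)\to H^*(S_0)$ factors through $H^*(S)=\FF_p$. By (C), it remains to show that the fibres of $S_0\to T_x$ are acyclic.

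Let $v\in T_x$, and extend it to $\bar L$ with valuation ring $(V,\mm)$. We claim that there is a point
\begin{equation}\label{point}
\xi\in O_{\bar L}(\bar L)\quad\text{with}\quad I(\xi)\subset\mm.
\end{equation}
Let $Z$ be the closure of $O_{\bar L}$ in $X\times\Spec V$. Suppose that the special fibre of $Z$ misses $O$. By geometric reductivity \cite{Hab}, disjoint closed invariant subsets are separated by an invariant function. So there is $f\in(k[X]\otimes V)^G=k[Q]\otimes V$ which vanishes on $Z$ and equals $1$ on the copy of $O$ in the special fibre. The value of $f$ at the point $\Spec V\to Q$ is then $0$, while its reduction modulo $\mm$ is $1$. This is impossible.

Hence the special fibre of $Z$ contains a point $y\in O(k)$. Dominating the local ring of $Z$ at $y$ by a valuation ring, we obtain a point of $O_{\bar L}$, over a valued extension of $\bar L$, which reduces to $y$. The theory of algebraically closed non-trivially valued fields is model complete \cite{Rob}, so such a point exists already over $\bar L$. This proves \eqref{point}.

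Choose a finite normal extension $L_1/L$ over which $\xi$ and all components of its reduced stabiliser are defined. Let $v_1$ be the induced valuation. Then $ML_1=L_1(G\xi)$. We have $I(\xi)\neq0$, because $\xi$ lies over the generic point of $Q$ and $I\cap k[Q]\neq0$. The preimage of $S_0$ in $\Val(L_1(G))_{v_1}$ is the set $W$ of Proposition \ref{cartan}. By that proposition and Lemmas \ref{orbit} and \ref{ext}, the fibre of $S_0$ over $v$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in Q$ be a closed point, and view $\varphi^{-1}(x)$ as a closed subset of a compactification of $Y$. Taking centres on $Y$ gives a map $T_x\to\varphi^{-1}(x)$, whose fibre over $y$ is $T_y$. By Proposition \ref{centre} and (C),
$$H^*(\varphi^{-1}(x))=H^*(T_x)=\FF_p.$$
Proper base change and constructibility give $R\varphi_*\FF_p=\FF_p$.

The Riemann--Hilbert functor of \cite{BL} is exact, commutes with higher direct images under proper morphisms, and sends $\FF_p$ to the colimit of $\OO$ along Frobenius. Hence the colimit of $R^i\varphi_*\OO_Y$ along Frobenius is zero for $i>0$. Since this sheaf is coherent, it is killed by a power of Frobenius.
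\end{proof}

\begin{Rem}
Boutot's theorem allows $X$ itself to have rational singularities. We have used the smoothness of $X$ in Proposition \ref{tube} and in \eqref{place}, and we do not prove the corresponding statement for singular $\FF_p$-rational $X$.
\end{Rem}

\section{Rational points and rings of invariants}

\begin{Cor}
Let $\varphi\colon Y\to Q$ be a proper birational morphism of varieties over $\FF_q$ which have reductive quotient singularities over $\overline{\FF}_q$. Then $\#\varphi^{-1}(x)(\FF_q)\equiv1\pmod p$ for every $x\in Q(\FF_q)$. In particular $\#Y(\FF_q)\equiv\#Q(\FF_q)\pmod p$.
\end{Cor}

\begin{proof}
The number of points of a proper $\FF_q$-scheme is congruent modulo $p$ to the alternating trace of Frobenius on its geometric $\FF_p$-cohomology \cite{Del}. Apply this to the fibres.
\end{proof}

\begin{Cor}\label{git}
Let a reductive group $G$ act on an acyclic smooth projective variety $X$ with a linearised ample line bundle. If $Q=X^{ss}\git G$ is non-empty, then $Q$ and every smooth proper variety birational to it are acyclic.
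\end{Cor}

\begin{proof}
By Proposition \ref{centre} and (C), all these varieties have the cohomology of $\Val(L)$, where $L=k(Q)$. For the same reason $\Val(k(X))$ is acyclic. By Lemma \ref{smith} we may assume that $G$ is connected.

Define $M$ from the closed orbit in the geometric generic fibre, as in the proof of Proposition \ref{centre}. The fibres of $\Val(M)\to\Val(L)$ are acyclic by the rationality of $G$ and Lemmas \ref{mono}, \ref{orbit} and \ref{ext}. So this map is an isomorphism on cohomology. By \eqref{place} it factors through $\Val(k(X))$.
\end{proof}

\begin{Cor}
Let $V$ be a finite-dimensional representation of a reductive group $G$, and let $\mm$ be the irrelevant ideal of $R=k[V]^G$. For every $i>0$, Frobenius is nilpotent on the part of non-negative degree of $H^i_\mm(R)$.
\end{Cor}

\begin{proof}
We may assume that $R\neq k$. The graded pieces of $H^i_\mm(R)$ are finite-dimensional and vanish in large degrees, so Frobenius is nilpotent on the part of positive degree. The part of degree zero vanishes for $i=1$, and equals $H^{i-1}(\operatorname{Proj}R,\OO)$ for $i\geq2$. By Corollary \ref{git}, applied to the projective space of $V$, the variety $\operatorname{Proj}R$ is acyclic. The Artin--Schreier sequence then shows that Frobenius is nilpotent on these groups.
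\end{proof}

\end{document}
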